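# Embeddability is undecidable in dimension four and in codimension two

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that no algorithm decides whether a compact triangulated 4-manifold, or a finite 3-dimensional simplicial complex, embeds in $\mathbb R^4$. We also prove that, for each $d\ge5$, no algorithm decides whether a finite $(d-2)$-dimensional complex embeds in $\mathbb R^d$. Both results hold for piecewise linear and for topological embeddings.

## 1. Introduction

All complexes are finite. For fixed $k\le d$, the problem $\mathrm{EMBED}(k,d)$ asks whether a given simplicial complex of dimension at most $k$ has a piecewise linear (PL) embedding in $\mathbb R^d$.

### Previous results

The problem is decidable for $d\le3$. The case $d=3$ is due to Matoušek, Sedgwick, Tancer and Wagner [MSTW]. It is also decidable when $2d\ge3(k+1)$, by Čadek, Krčál and Vokřínek [ČKV].

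Matoušek, Tancer and Wagner [MTW] proved that all remaining cases are NP-hard, and that the problem is undecidable when $d\ge5$ and $k\ge d-1$. They raised the possibility that the other NP-hard cases are undecidable too. To my knowledge, two basic questions have remained open.

**Dimension four.** The undecidability proof in [MTW] uses Novikov's theorem that $S^d$ is unrecognizable for $d\ge5$. Whether $S^4$ is recognizable is open. Recent work of Kegel, Li and Ren [KLR] reaches $\#_7(S^2\times S^2)$ topologically and $\#_9(S^2\times S^2)$ smoothly. No case of $\mathrm{EMBED}(k,4)$ was known to be undecidable.

**Codimension greater than one.** Filakovský, Wagner and Zhechev [FWZ] announced undecidability for $8\le d\le(3k+1)/2$. Skopenkov exhibited a gap in their proof and restated the claim as a conjecture [Sk, Conjecture 3.2]. Freedman and Krushkal [FK, §2] treated a relative problem in codimension two, in which part of the embedding is prescribed. They noted that their argument does not extend directly to the absolute problem, because the fundamental group of the complement is then not controlled.

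### New results

**Theorem A.** There is an algorithm which, given an integer polynomial $\Phi$ and an integer $r\ge1$, constructs a triangulated compact connected orientable PL 4-manifold $N$, with boundary a connected sum of copies of $S^1\times S^2$, such that:

1. If $\Phi$ has a zero in nonnegative integers, then $N$ PL embeds in $\mathbb R^4$.
2. Otherwise, the 3-skeleton of $N$ has no topological embedding in any closed simply connected topological 4-manifold $Z$ with $b_2(Z)<r$.

Disjoint sets $A_+,A_-\subset\mathbb N$ are *computably inseparable* if no computable set contains $A_+$ and misses $A_-$.

**Theorem B.** For each $d\ge5$ there are a computable sequence of complexes $K_n$ of dimension at most $d-2$, and computably inseparable sets $A_\pm$, such that:

1. If $n\in A_+$, then $K_n$ PL embeds in $\mathbb R^d$.
2. If $n\in A_-$, then $K_n$ has no topological embedding in $\mathbb R^d$.

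Each $K_n$ is obtained from one fixed complex by attaching a single 2-disc.

Since Hilbert's tenth problem is undecidable [Mat], these theorems give the following.

**Corollary.** $\mathrm{EMBED}(k,d)$ and its topological version are undecidable whenever
$$d\ge4\qquad\text{and}\qquad\max(3,d-2)\le k\le d.$$
Embeddability of 3-complexes in any fixed closed simply connected 4-manifold is also undecidable.

The new cases are $(3,4)$, $(4,4)$, and $(d-2,d)$ for every $d\ge5$. They include all codimension-two cases of [Sk, Conjecture 3.2]. We do not settle $\mathrm{EMBED}(2,4)$, higher codimensions, or the recognition of $S^4$.

Smooth embeddability of compact 4-manifolds in $\mathbb R^4$ is undecidable as well. A PL 4-manifold has a unique smoothing, so in Theorem A(1) the interior of $N$ is diffeomorphic to an open subset of $\mathbb R^4$. Moreover, $N$ embeds smoothly in its own interior.

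### The method

For Theorem B, we borrow the idea by which Conant, Schneiderman and Teichner compute Milnor invariants from twisted Whitney towers [CST, §4]. They read link longitudes in the complement of a 2-complex. The fundamental group of that complement is unknown, but Alexander duality and the Stallings–Dwyer theorem control its nilpotent quotients. In their computation, the twisting of a disc appears as the exponent of a meridian.

Both of our proofs study the complement of an unknown embedding.

- In Theorem A, the abelian quotient suffices. It makes the boundary curves of $N$ into powers of one element, and the exponents, which resemble the twistings above, are the unknowns of a Diophantine system. The group $\pi_1N$ tests whether they form a solution.
- In Theorem B, we use all the mod 2 nilpotent quotients. They supply the control of the complement that was missing in [FK].

Other ingredients are credited where they are used.

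## 2. Exponential equations

An *exponential system* is a finite set of equations in integer unknowns $y_1,\dots,y_n$, each of one of the forms
$$y_i=1,\qquad y_i+y_j=y_k,\qquad 2^{y_i}y_j=y_k.$$
The last equation is read in $\mathbb Q$. Undecidability of such systems goes back at least to Büchi and Senger [BS]. We include a proof of the form we need.

**Lemma 1.** From $\Phi$ one can compute an exponential system that is solvable if and only if $\Phi$ has a zero in nonnegative integers.

*Proof.* With auxiliary unknowns, the equation $\Phi=0$ becomes a system of equations $x=1$, $x+y=z$ and $xy=z$ in nonnegative integers. So it suffices to express nonnegativity and multiplication, again allowing auxiliary unknowns.

We have $x\ge0$ if and only if $2^x\cdot1$ is an integer.

For $e\ge1$ and $f\ge0$, we have $e\mid f$ if and only if $(2^e-1)\mid(2^f-1)$. This holds if and only if $2^eq+1=2^f+q$ for some integer $q$. So divisibility is expressible.

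For $x,y,z\ge0$, put $T=2^{x+y+z}$. Then $Ty+z\equiv z-xy\pmod{T+x}$ and $|z-xy|<T$. Hence
$$z=xy\iff(T+x)\mid(Ty+z).$$
Both $T$ and $Ty$ are expressible, so multiplication is expressible. ∎

Fix such a system $\mathcal S$ for Sections 3 and 4.

## 3. A presentation that tests a solution

We use standard facts about amalgamated products and HNN extensions [LS, Chapter IV]. The constituent groups embed, reduced words are nontrivial, and both constructions preserve torsion-freeness. In particular:

**(F)** If subgroups $A$ and $A'$ of the two factors of an amalgam each meet the amalgamated subgroup trivially, then they generate $A*A'$.

The group
$$B=\langle a,b\mid bab^{-1}=a^2\rangle$$
acts faithfully on $\mathbb Q$ by $a(x)=x+1$ and $b(x)=2x$. Its subgroups $\langle a\rangle$ and $\langle b\rangle$ are infinite cyclic and meet trivially. The element $b^{-1}ab$ is translation by $1/2$, so it commutes with $a$ but does not lie in $\langle a\rangle$.

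Take generators $a,s,c,g,h_1,\dots,h_n$, and abbreviate $b=sas^{-1}$. Form the following *test words*.

| Source | Test word |
|---|---|
| an equation $y_i=1$ | $h_ia^{-1}$ |
| an equation $y_i+y_j=y_k$ | $h_ih_jh_k^{-1}$ |
| an equation $2^{y_i}y_j=y_k$ | $(sh_is^{-1})\,h_j\,(sh_is^{-1})^{-1}h_k^{-1}$ |
| each index $i$ | $[h_i,\ b^{-1}ab]$ |

Under the substitution $h_i=a^{y_i}$ we have $sh_is^{-1}=b^{y_i}$, so the test words become words in $a$ and $b$. In $B$, the commutators are trivial. The other words are the translations by $y_i-1$, by $y_i+y_j-y_k$ and by $2^{y_i}y_j-y_k$. Thus:

**(T)** After the substitution $h_i=a^{y_i}$, all test words are trivial in $B$ if and only if $y$ solves $\mathcal S$.

This encoding of equations in $B$ follows Ganardi and Lohrey; see [BGZ, Appendix E].

List the test words as $t_1,\dots,t_\ell$, and put
$$w=(c\,t_1c^{-1})(c^2t_2c^{-2})\cdots(c^\ell t_\ell c^{-\ell}).$$
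Let $\Pi$ be the group with the $n+4$ generators above and the four relators
$$R_1=bab^{-1}a^{-2},\quad R_2=csc^{-1}s^{-2},\quad R_3=gcg^{-1}c^{-2},\quad R_4=wgw^{-1}g^{-2}.$$
The pattern is that of Higman's group [Hi]. Bridson [Br] and Lishak [Li] used related constructions to obtain complicated balanced presentations of the trivial group.

A *move* on a list of relators replaces one relator $R$ by a word equal to $R^{\pm1}$ modulo the other relators.

**Lemma 2.** If $y$ solves $\mathcal S$, then moves transform the list
$$R_1,\ R_2,\ R_3,\ R_4,\ h_1a^{-y_1},\dots,\ h_na^{-y_n}$$
into the list of generators.

*Proof.* By (T), the word $w$ is trivial modulo $R_1$ and the relators $h_ia^{-y_i}$. So we may replace $R_4$ by $g$. Then successively replace $R_3$ by $c$, $R_2$ by $s$, $R_1$ by $a$, and each $h_ia^{-y_i}$ by $h_i$. ∎

**Lemma 3.** Suppose $\mathcal S$ has no solution. For every $m\in\mathbb Z$ and $y\in\mathbb Z^n$ there are a group $G$, an element $u\in G$ of infinite order, and a homomorphism $\Pi\to G$ with
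$$a\mapsto u^m,\qquad h_i\mapsto u^{y_i}.$$

*Proof.* If $m=0$, take $G=\langle u\rangle$ and send $a,s,c,g$ to $1$. Assume now that $m\ne0$.

*Step 1: some test word survives.* The group $\langle a,s\mid R_1\rangle$ is the HNN extension of $B$ in which $sas^{-1}=b$. Put
$$G_1=\langle a,s\mid R_1\rangle *_{a=u^m}\langle u\rangle.$$
This group is torsion-free and contains $B$ and $\langle u\rangle\cong\mathbb Z$. Let $\bar t_j\in G_1$ be the value of $t_j$ at $h_i=u^{y_i}$.

If $m\nmid y_i$ for some $i$, then $[u^{y_i},b^{-1}ab]$ is a reduced word of length four in the amalgam, so it is nontrivial. Otherwise $u^{y_i}=a^{y_i/m}$ for all $i$, and (T) applies because $y/m$ is not a solution. In both cases some $\bar t_j$ is nontrivial.

All the $\bar t_j$ lie in the kernel $A$ of the homomorphism $G_1\to\mathbb Z$ given by $s\mapsto1$ and $a,u\mapsto0$. Note that $A\cap\langle s\rangle=1$.

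*Step 2: a free subgroup.* Put
$$G_2=G_1*_{\langle s\rangle}\langle s,c\mid R_2\rangle.$$
By (F), the subgroups $A$ and $\langle c\rangle$ generate $A*\langle c\rangle$.

Let $\bar w$ be the value of $w$, and let $j_1<\dots<j_k$ be the indices with $\bar t_j\ne1$. Then
$$\bar w=c^{j_1}\,\bar t_{j_1}\,c^{j_2-j_1}\cdots\bar t_{j_k}\,c^{-j_k}$$
is reduced in this free product. Since $k\ge1$, we have $\bar w\notin\langle c\rangle$.

By Kurosh's subgroup theorem, $\langle c,\bar w\rangle=\langle c\rangle*H$ for some $H\ne1$. By Grushko's theorem $H$ is cyclic, and it is infinite because $G_2$ is torsion-free. So $\langle c,\bar w\rangle$ is free of rank two. Its generating pair $c,\bar w$ is therefore a basis.

*Step 3: the last two relators.* Put
$$G_3=\langle c,g\mid R_3\rangle*_{\langle g\rangle}\langle g,v\mid vgv^{-1}=g^2\rangle.$$
By (F), the elements $c,v$ freely generate a subgroup of $G_3$.

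Let $G$ be the amalgam of $G_2$ and $G_3$ along these two free subgroups, identifying $c$ with $c$ and $\bar w$ with $v$. All four relators hold in $G$ at $h_i=u^{y_i}$. Since $G$ contains $G_1$, the element $u$ has infinite order. ∎

## 4. Proof of Theorem A

### 4.1. The manifold

Let $\Pi_r$ be the free product of $r$ copies of $\Pi$, with the evident presentation. Write $a_j$ and $h_{j,i}$ for the generators $a$ and $h_i$ in the $j$th copy. For embeddings in $\mathbb R^4$, the case $r=1$ is enough.

Let $W$ be the orientable 5-dimensional handlebody with one 0-handle and one 1-handle for each generator. Then $\pi_1\partial W$ is free on the generators. By general position, choose the following disjointly embedded objects in $\partial W$:

- a circle representing each of the $4r$ relators;
- a wedge $\Gamma$ of $r(n+1)$ circles, representing the based elements $a_j$ and $h_{j,i}$.

Attach 2-handles along the relator circles, away from $\Gamma$ and with any framings. Call the result $W'$. As in Markov's construction [Mar], we have $\pi_1\partial W'=\Pi_r$.

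Let $V$ be a small regular neighbourhood of $\Gamma$ in $\partial W'$, and put
$$N=\partial W'\setminus\operatorname{int}V,\qquad Y=\partial N=\partial V\cong\#_{r(n+1)}(S^1\times S^2).$$

These choices are witnessed by finite, checkable data: subdivisions, edge loops representing given elements of a free group, and simplicial isomorphisms giving the framings. So a triangulation of $N$ can be found by exhaustive search. Subdivide it barycentrically, so that $Y$ is a full subcomplex. Let $K$ be the 3-skeleton.

Since $\Gamma$ has codimension three, the maps $\pi_1N\to\pi_1\partial W'$ and $\pi_1Y\to\pi_1V$ are isomorphisms. Thus $\pi_1N=\Pi_r$. The group $\pi_1Y$ is free on elements $\alpha_j$ and $\eta_{j,i}$, which map to $a_j$ and $h_{j,i}$.

The relators $R_1,\dots,R_4$ abelianize to $-a,-s,-c,-g$. Hence:

**(H)** The map $H_1(Y;\mathbb Z)\to H_1(N;\mathbb Z)$ is onto and kills every $\alpha_j$.

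### 4.2. A solution gives an embedding

We recall the theorem of Andrews and Curtis [AC], with its proof.

**Lemma 4.** Attach 2-handles to $W$, with any framings, along circles representing a list of relators. If moves transform this list into the list of generators, then the result is a PL 5-ball.

*Proof.* Homotopic embeddings of a closed 1-manifold in a 4-manifold are ambient isotopic [RS, Chapter 5].

To perform a move on one relator, attach all the other 2-handles first. The fundamental group of the resulting boundary is presented by the other relators. In that boundary, the old and new attaching circles are homotopic up to orientation, hence isotopic. So the move, with a suitable new framing, preserves the manifold.

After the last move, the attaching link is isotopic to the standard link that runs once over each 1-handle. The handles then cancel, whatever the framings. ∎

Suppose $y$ solves $\mathcal S$. In $\operatorname{int}V$, choose disjoint circles representing the elements $\eta_{j,i}\alpha_j^{-y_i}$. Attach 2-handles to $W'$ along them. By Lemmas 2 and 4, the result is a 5-ball.

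The new handles were attached inside $V$, so $N$ is a proper subpolyhedron of the boundary $S^4$. Hence $N$ PL embeds in $\mathbb R^4$. This proves Theorem A(1).

### 4.3. An embedding gives a solution

Suppose $K$ is topologically embedded in a closed simply connected 4-manifold $Z$ with $b_2(Z)<r$. The embedding may be wild. We identify $K$ with its image.

**Step 1: the complementary regions.** This step adapts an argument of [MTW, §3].

Let $D$ be either $Y$ or a closed 4-simplex of $N$. Put $S_D=D\cap K$, a closed connected 3-manifold. We claim that $K\setminus S_D$ is connected.

First, $N\setminus D$ is connected. This is clear for $D=Y$. If $D$ is a simplex, then $D\cap Y$ is empty or a face, so
$$H_c^3(D\setminus Y;\mathbb F_2)=H^3(D,D\cap Y;\mathbb F_2)=0.$$
By duality, $\operatorname{int}N\setminus D$ is connected, and it is dense in $N\setminus D$.

Next, every 4-simplex $\tau\ne D$ meets $D$ in a proper face, possibly empty. So $\partial\tau\setminus D$ is nonempty and connected. A separation of $K\setminus S_D$ would therefore extend to a separation of $N\setminus D$, by assigning $\tau\setminus D$ to the side containing $\partial\tau\setminus D$. This proves the claim.

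Since $H_1(Z;\mathbb F_2)=0$, duality shows that the complement of a proper compact subset $X\subset Z$ has
$$1+\dim\check H^3(X;\mathbb F_2)$$
components. In particular, $Z\setminus S_D$ has two components. Both have frontier $S_D$, since no proper closed subset of $S_D$ separates $Z$.

By the claim, one of these two components misses $K$. Call it $U_D$. It is a component of $Z\setminus K$. The sets $U_D$ are distinct, because their frontiers are distinct.

There are no other components. Indeed, (H) and the connectedness of $Y$ give
$$H_3(N;\mathbb F_2)\cong H^1(N,Y;\mathbb F_2)=0.$$
Also $H_4(N;\mathbb F_2)=0$. So $H_3(K;\mathbb F_2)\cong H_4(N,K;\mathbb F_2)$, whose dimension is the number of 4-simplices. The number of components of $Z\setminus K$ is one more than this, as required.

Put
$$C=U_Y\cup Y,\qquad P=Z\setminus U_Y.$$
These sets are compact, with $P\cup C=Z$ and $P\cap C=Y$.

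For each 4-simplex $\sigma$, Tietze's theorem extends the inclusion $\partial\sigma\to\sigma$ over $U_\sigma\cup\partial\sigma$. Together these extensions give a continuous map
$$q\colon P\to N\qquad\text{with }q|_K=\mathrm{id}.$$

**Step 2: reading the exponents.** Consider the Mayer–Vietoris sequence in integral Čech cohomology:
$$\check H^1(P)\oplus\check H^1(C)\longrightarrow H^1(Y)\longrightarrow H^2(Z).$$
Evaluation on $\alpha_1,\dots,\alpha_r$ is a surjection $e\colon H^1(Y)\to\mathbb Z^r$. It vanishes on classes coming from $P$, because each $\alpha_j$ is null-homologous in $K\subset P$ by (H).

If $e$ also vanished on all classes coming from $C$, then a subgroup of $H^2(Z)$ would surject onto $\mathbb Z^r$. This is impossible because $b_2(Z)<r$.

So there is a class $\lambda\in\check H^1(C)$ with $\lambda(\alpha_{j_0})\ne0$ for some $j_0$. Represent it by a continuous map $C\to S^1$, also denoted $\lambda$.

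**Step 3: testing the exponents.** Suppose $\mathcal S$ has no solution. Apply Lemma 3 to the $j$th copy of $\Pi$, with
$$m=\lambda(\alpha_j),\qquad y_i=\lambda(\eta_{j,i}).$$
Amalgamate the $r$ resulting groups along their infinite cyclic subgroups $\langle u\rangle$. This gives a group $G$, an element $u\in G$ of infinite order, and a homomorphism $\rho\colon\pi_1N\to G$ such that
$$\rho(\gamma)=u^{\lambda(\gamma)}\qquad\text{for all }\gamma\in\pi_1Y.$$

Let $f\colon N\to K(G,1)$ induce $\rho$, and let $\iota\colon S^1\to K(G,1)$ represent $u$. The maps $f$ and $\iota\circ\lambda$ are homotopic on $Y$. By homotopy extension, we may assume that they agree there.

Then $f\circ q$ on $P$ and $\iota\circ\lambda$ on $C$ define a continuous map $Z\to K(G,1)$. It sends the loop $\alpha_{j_0}$ to $u^{\lambda(\alpha_{j_0})}\ne1$. This contradicts the simple connectivity of $Z$.

So $\mathcal S$ has a solution. By Lemma 1, this proves Theorem A(2). ∎

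## 5. Proof of Theorem B

In this section, homology and linking numbers have coefficients in $\mathbb F_2$.

For a group $G$, put $G_{(1)}=G$ and $G_{(k+1)}=[G,G_{(k)}]\,G_{(k)}^2$. This series reaches $1$ in every finite 2-group.

**Stallings' theorem** [St, Theorem 3.4]. If $G\to G'$ induces an isomorphism on $H_1(-;\mathbb F_2)$ and a surjection on $H_2(-;\mathbb F_2)$, then it induces isomorphisms $G/G_{(k)}\to G'/G'_{(k)}$ for all $k$.

### 5.1. A word problem visible in finite 2-groups

Results of the following kind go back to Gurevich [Gu] for semigroups and Kharlampovich [Kh] for finite nilpotent groups. We prove the statement we need.

**Lemma 5.** There are a finitely presented group $\pi$, a computable sequence of words $w_n$, and computably inseparable sets $A_\pm$ such that:

- if $n\in A_+$, then $w_n=1$ in $\pi$;
- if $n\in A_-$, then $w_n$ has nontrivial image under a homomorphism from $\pi$ to a finite 2-group.

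*Proof.* Choose computably enumerable, computably inseparable sets $A_\pm$. Choose a deterministic Turing machine that halts in state $q_\pm$ exactly on the inputs in $A_\pm$.

In the usual way, encode configurations as words over a finite alphabet $\Lambda$, with two end markers and one state letter. Encode steps by finitely many rules $l\to l'$ between nonempty words. Blanks are added at the ends when needed and are never removed. The rules then have these properties:

- No rule decreases length.
- A configuration has at most one successor, and a halted configuration has none.
- For each rule, $xly$ is a configuration if and only if $xl'y$ is.

Let $\kappa_n$ be the initial configuration on input $n$. Let $\mathcal R$ be the quotient of the free associative algebra $\mathbb F_2\langle\Lambda\rangle$ by the relations $l=l'$ and $q_+=0$. Let $I$ be the ideal generated by $\Lambda$, so that $\mathcal R/I=\mathbb F_2$.

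If $n\in A_+$, then $\kappa_n=0$ in $\mathcal R$.

If $n\in A_-$, let $\kappa$ be the final configuration, and let $\mathcal C$ be the set of configurations whose runs end at $\kappa$. Words in $\mathcal C$ have length at most $|\kappa|$ and do not contain $q_+$. For each rule, $xly\in\mathcal C$ if and only if $xl'y\in\mathcal C$.

Consider the linear functional that sums the coefficients of the words in $\mathcal C$. By the properties just listed, it descends to the finite ring $\mathcal R/I^m$, where $m=|\kappa|+1$. It takes the value $1$ on $\kappa_n$. So $\kappa_n\notin I^m$.

We now pass to groups. The Steinberg group $\mathrm{St}_4(\mathcal R)$ has generators $x_{ij}(t)$, for $t\in\mathcal R$ and distinct $i,j\in\{1,2,3,4\}$. Its relations are
$$x_{ij}(t)x_{ij}(t')=x_{ij}(t+t'),$$
$$[x_{ij}(t),x_{jk}(t')]=x_{ik}(tt')\quad(i\ne k),\qquad[x_{ij}(t),x_{kl}(t')]=1\quad(j\ne k,\ i\ne l).$$
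Krstić and McCool proved that $\mathrm{St}_4$ of a finitely presented ring is a finitely presented group [KM, Theorem 3].

Sending the generators to elementary matrices gives homomorphisms
$$\mathrm{St}_4(\mathcal R)\to\mathrm{GL}_4(\mathcal R/I^m)\to\mathrm{GL}_4(\mathbb F_2).$$
Let $\pi$ be the kernel of the composite, which does not depend on $m$. It has finite index, so it is finitely presented.

Put $w_n=x_{12}(\kappa_n)\in\pi$. The commutator relations express $w_n$ computably in the finitely many generators $x_{ij}(t)$ with $t\in\Lambda\cup\{1\}$. Reidemeister–Schreier rewriting then expresses it in generators of $\pi$.

For $n\in A_+$ we have $w_n=x_{12}(0)=1$. For $n\in A_-$, the image of $w_n$ in the finite 2-group $1+M_4(I/I^m)$ is nontrivial. ∎

### 5.2. Forcing odd intersections

Say that PL discs of dimensions $p$ and $q$ in $S^d$, with $p+q=d$, *cross* at $x$ if a PL chart at $x$ carries them to complementary coordinate planes.

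Let $f$ be a topological embedding in $\mathbb R^d$ of a neighbourhood of $x$ in their union. Choose small subdiscs $D^p$ and $D^q$ centred at $x$. Define $i_x(f)$ to be the mod 2 degree of the Gauss map
$$\partial(D^p\times D^q)\to S^{d-1},\qquad(v,v')\mapsto\frac{f(v)-f(v')}{|f(v)-f(v')|}.$$
It does not depend on the subdiscs.

Suppose a $p$-chain $c$ and a $q$-cycle $z'$ meet only in finitely many crossings, none on $\partial c$. For every embedding $f$ of the union of their supports,
$$\operatorname{lk}(f\partial c,fz')=\sum_x i_x(f).\tag{1}$$
Indeed, the left side is the degree of the Gauss map on $\partial c\times z'$. Removing the small products $D^p\times D^q$ from $c\times z'$ gives a homology from this cycle to the sum of their boundaries. The Gauss map is defined on that homology.

In general $i_x(f)$ can vanish. The next lemma prevents this. It is a local form of the van Kampen-type lemma of Segal and Spież [SS, Lemma 1.4].

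**Lemma 6.** Let discs of dimensions $2\le p\le q$ cross at $x$. Every neighbourhood of $x$ contains a compact $q$-dimensional polyhedron $Q$, containing a neighbourhood of $x$ in each disc, such that $i_x(f)=1$ for every topological embedding $f\colon Q\to\mathbb R^d$.

*Proof.* Take disjoint vertex sets $V_1$ and $V_2$ of sizes $p+1$ and $q+2$, and fix $v_0\in V_1$. Let $L$ be the complex on these $d+3$ vertices whose faces are:

- the sets containing $v_0$ of size at most $p+1$;
- the sets omitting $v_0$ of size at most $q+1$.

Of any two complementary vertex sets, exactly one is a face.

For a generic PL map $L\to\mathbb R^d$, let $\nu$ be the mod 2 number of intersections between disjoint faces whose dimensions sum to $d$. We check that $\nu$ does not depend on the map.

During a generic homotopy, the parity for a pair of faces can change only when disjoint faces $\sigma,\tau$ with dimensions summing to $d-1$ meet. Such an event changes the parity for each pair obtained by adding one vertex to $\sigma$ or to $\tau$. There are exactly two unused vertices, $v$ and $v'$. By complementarity, exactly two of the four sets
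$$\sigma\cup\{v\},\quad\tau\cup\{v'\},\quad\sigma\cup\{v'\},\quad\tau\cup\{v\}$$
are faces. So $\nu$ is unchanged.

Let $F$ be $L$ with the maximal face $V_1$ removed. Given an embedding $f$ of $F$, approximate it by a generic PL map that keeps disjoint faces disjoint. Extend this map generically over $V_1$. Only intersections of $V_1$ with the sphere $\partial V_2$ contribute to $\nu$. Hence
$$\nu=\operatorname{lk}(f\partial V_1,f\partial V_2).$$

No face of $F$ contains $V_1$ or $V_2$, so $F$ is a subcomplex of the join $\partial V_1*\partial V_2=S^d$. In this embedding the linking number is $1$. It is therefore $1$ for every embedding of $F$.

In this join, choose a point $x_0$ interior to a facet of $\partial V_2$. The disc $x_0*\partial V_1$ meets $\partial V_2$ in a single crossing, at $x_0$. Put
$$Q_0=F\cup(x_0*\partial V_1).$$
By (1), we have $i_{x_0}(f)=1$ for every embedding $f$ of $Q_0$.

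Finally, choose a PL embedding of a neighbourhood $O$ of $x_0$ into the given neighbourhood of $x$, matching the crossing discs. Since $Q_0\ne S^d$, some PL homeomorphism of $S^d$ is the identity near $x_0$ and squeezes $Q_0$ into $O$. Let $Q$ be the resulting image of $Q_0$. ∎

### 5.3. The complexes

Combining van Kampen's parity argument with Stallings' theorem is an idea of Freedman, Krushkal and Teichner [FKT]. Here we use it to control the complement for an arbitrary finitely presented group.

Fix $d\ge5$, and take $\pi$, $w_n$ and $A_\pm$ from Lemma 5. Embed a connected 2-complex $X$ with $\pi_1X=\pi$ in $S^d$. Let $M$ be a regular neighbourhood of $X$, and put $E=S^d\setminus\operatorname{int}M$.

**A complex carrying the dual homology.** There is a polyhedron $J\subset\operatorname{int}E$ of dimension at most $d-2$ such that
$$H_k(J)\to H_k(E)\quad\text{is an isomorphism for }k=d-3,\ d-2.\tag{2}$$

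To construct it, remove an open boundary collar from $E$ and take the $(d-2)$-skeleton of what remains. This gives an isomorphism in degree $d-3$ and a surjection in degree $d-2$.

If a nonzero $(d-2)$-cycle lies in the kernel, delete one open top simplex in its support. This preserves $H_{d-3}$, because the boundary of that simplex also bounds the rest of the cycle. It preserves surjectivity, because the kernel cycle can be added to any cycle using that simplex. Repeating this gives (2).

**Chains recording the linking numbers.** For $i=1,2$, Mayer–Vietoris gives
$$H_i(\partial M)\cong H_i(M)\oplus H_i(E).$$
So we can choose $i$-cycles $z$ in $\partial M$ that represent a basis of $H_i(M)$, each bounding a PL chain $c_z$ in $E$. Choose also cycles $z'$ representing a basis of $H_{d-1-i}(J)$.

By (2) and Alexander duality, the matrix
$$\big(\operatorname{lk}(z,z')\big)\tag{3}$$
is square and invertible for each of $i=1,2$.

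By general position, each $c_z$ meets each $z'$ of complementary dimension only in finitely many crossings. At each crossing choose a polyhedron $Q\subset\operatorname{int}E$ as in Lemma 6. It may meet the other polyhedra in any way.

**Definition of $K_n$.** Triangulate $M$ so that $X$ and the cycles $z$ are subcomplexes, and let $P$ be its 2-skeleton. Let $K\subset S^d$ be the union of $P$, $J$, the supports of the chains $c_z$, and all the polyhedra $Q$.

Since $3\le d-2$, we have $\dim K\le d-2$. Moreover,
$$\pi_1P=\pi,\qquad P\cap J=\varnothing,\qquad K\cap\operatorname{int}M\subset P.$$

Fix a triangulation of $K$ with $X$ as a subcomplex. Let $K_n$ be obtained by attaching a triangulated 2-disc along an edge loop in $X$ representing $w_n$. The sequence $K_n$ is computable.

### 5.4. The two cases

**If $n\in A_+$, then $K_n$ PL embeds.** The attaching loop is null-homotopic in $X$. So the inclusion of $P$ extends over the new disc, sending it into $X\subset\operatorname{int}M$.

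The union of $P$ and the disc is 2-dimensional, and $d\ge5$. By general position, an arbitrarily small perturbation relative to $P$ makes this map a PL embedding [RS, Chapter 5]. The disc stays in $\operatorname{int}M$, which meets $K$ only in $P$. Thus $K_n$ PL embeds in $S^d$, and hence in $\mathbb R^d$.

**If $n\in A_-$, then $K_n$ does not embed.** Suppose $f\colon K_n\to\mathbb R^d\subset S^d$ is a topological embedding. Put $U=S^d\setminus f(J)$. By Alexander duality, $U$ is connected, and linking gives perfect pairings
$$H_i(U)\times H_{d-1-i}(J)\to\mathbb F_2\qquad(i=1,2).$$

By (1) and Lemma 6, $\operatorname{lk}(fz,fz')$ is the mod 2 number of crossings of $c_z$ with $z'$. That number is $\operatorname{lk}(z,z')$. Since (3) is invertible, the cycles $fz$ form bases of $H_1(U)$ and $H_2(U)$.

We have $H_1(P)=H_1(M)$, and all the cycles $z$ lie in $P$. So $f\colon P\to U$ induces an isomorphism on $H_1$ and a surjection on $H_2$. By Hopf's theorem, $H_2(U)\to H_2(\pi_1U)$ is onto. Hence the homomorphism $\pi\to\pi_1U$ satisfies the hypotheses of Stallings' theorem.

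The attached disc is disjoint from $J$, so $w_n$ maps to $1$ in $\pi_1U$. By Stallings' theorem, $w_n\in\pi_{(k)}$ for every $k$. Therefore $w_n$ maps to $1$ in every finite 2-group. This contradicts Lemma 5 and proves Theorem B. ∎
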